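\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{mthm}{Main Theorem}
\newtheorem*{mcor}{Main Corollary}

\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}

\title{Iterating very small trees: recognition and convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every outer automorphism of a free group has asymptotically periodic dynamics on compactified outer space, with a period that depends only on the rank. This answers a question of Levitt--Lustig. More precisely, after passing to a uniform power, the iterates of any very small tree converge once they are divided by $n^m\lambda^n$ for suitable $m$ and $\lambda$. If $\lambda>1$, the limit is one of Mutanguha's dominating trees, and we determine $\lambda$, $m$, and the laminations that contribute to the limit. We also strengthen his universality theorem: a very small tree is a dominating tree as soon as its backward orbit accumulates on zero.
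\end{abstract}

\section*{Introduction}

Mutanguha associated a cone of \emph{dominating trees} to every free group automorphism, and he proved that it is universal among trees on which the automorphism is represented by an expanding map~\cite{Mut24}. In this paper, we drop the assumption that the automorphism is represented on the tree. We determine what happens to an arbitrary very small tree under iteration of an arbitrary automorphism. The dominating trees turn out to be the limits of all exponentially growing orbits, and the only trees whose backward orbits approach zero.

\subsection*{Dominating trees as attractors}

Let $F$ be a free group of finite rank $N\ge2$. We identify a minimal very small $F$-tree~$T$ with its translation length function $\|\cdot\|_T\in\mathbb R^F$. Sums and limits of trees are taken in~$\mathbb R^F$, and $\Out(F)$ acts by $\|g\|_{T\psi}=\|\psi(g)\|_T$.

An outer automorphism $\psi$ has finitely many attracting laminations. Each such lamination~$\Lambda$ is invariant under a suitable power $\phi$ of $\psi$, which stretches it by a factor $\lambda(\Lambda)>1$. It is \emph{dominating} if $\lambda(\Lambda')<\lambda(\Lambda)$ for every attracting lamination $\Lambda'\supsetneq\Lambda$. Mutanguha constructs a tree $\delta_\Lambda$ for each dominating~$\Lambda$ (see Theorem~\ref{thm-mut}). The nonzero nonnegative combinations of the $\delta_\Lambda$ are very small trees, and they form the \emph{dominating cone}~$\cD[\psi]$. We say that a tree~$T$ \emph{sees} a lamination if some leaf has unbounded image under an orbit map $F\to T$.

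\begin{mthm}[Theorems~\ref{thm-recognition} and~\ref{thm-limit}]
There is an integer $q\ge1$, depending only on $N$, with the following property. Let $\psi\in\Out(F)$, let $\phi=\psi^q$, and let $T$ be any minimal very small $F$-tree.

\smallskip\noindent\textup{\bf Recognition.} The tree $T$ is in $\cD[\psi]$ if and only if $0$ is an accumulation point of $(T\psi^{-n})_{n\ge0}$.

\smallskip\noindent\textup{\bf Convergence.} There are a real number $\lambda>0$ and an integer $m\ge0$ such that
\[ T_\infty=\lim_{n\to\infty}\frac{T\phi^n}{n^m\lambda^n} \]
exists and is a nontrivial very small tree. Exactly one of the following holds.
\begin{enumerate}
\item $T$ sees an attracting lamination. Then $\lambda>1$ is the largest stretch factor of such a lamination. Among the chains of attracting laminations that are seen by $T$ and have stretch factor $\lambda$, the longest have $m+1$ elements. The tree $T_\infty\in\cD[\psi]$ is a combination, with positive weights, of the $\delta_\Lambda$ for which $\Lambda$ is the top of a longest chain.
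\item $\lambda=1$. Then $T_\infty\phi=T_\infty$, and $T_\infty$ is simplicial if $m\ge1$.
\item $T\in\cD[\psi^{-1}]$. Then $\lambda<1$, $m=0$, and $T_\infty\in\cD[\psi^{-1}]$.
\end{enumerate}
\end{mthm}

The uniqueness part of the main theorem of~\cite{Mut24} assumes that the metric is factored, that there is an equivariant expanding dilation, and that each factor has prescribed loxodromic elements. The main corollary there assumes an equivariant expanding homothety. Either assumption gives $T\psi^{-n}\to0$ at once, and the recognition statement shows that this alone puts $T$ in the cone.

\medskip\noindent\textbf{An application to outer space.}
Levitt--Lustig proved that automorphisms of $F$ have asymptotically periodic dynamics on $F\cup\partial F$. They noted that mapping classes behave in the same way on the Thurston boundary, and they asked about the action of $\Out(F)$ on the boundary of outer space~\cite[Introduction]{LL08}. The answer is positive.

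\begin{mcor}
For every $\psi\in\Out(F)$ and every point $[T]$ of compactified outer space, the sequence $[T]\psi^{qn}$ converges. In particular, every recurrent point of $\psi$ is periodic with period dividing $q$, and $\psi$ has zero topological entropy on compactified outer space.
\end{mcor}

\subsection*{Some historical context}

Convergence of orbits was known for special classes of automorphisms. Cohen--Lustig treated Dehn twists~\cite{CL95}, and Bestvina--Feighn--Handel treated unipotent polynomially growing automorphisms~\cite{BFH05}; see also~\cite{LY17}. For fully irreducible automorphisms, Levitt--Lustig proved north--south dynamics~\cite{LL03}, building on~\cite{BFH97}. Relative versions of their theorem appear in~\cite{Gup16,FMS21}. The convergence criteria of~\cite{Mut24} allow general exponentially growing automorphisms. They require trivial arc stabilizers, and they require the tree to be elliptic or already invariant on a suitable subgroup system.

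When $T$ lies in outer space itself, Levitt showed that $\|\phi^n(g)\|_T$ grows like $n^m\lambda^n$ up to multiplicative constants, and he read the growth type from the poset of laminations~\cite{Lev09}. See~\cite{CHHL25} for a recent extension to other groups, and~\cite{LU17} for sharp asymptotics of reducible substitutions. Our treatment of exponential growth follows these ideas, with bounded cancellation used as in~\cite{BFH97,LL03}.

The new difficulty on the boundary is that lengths can stay bounded, decay, or grow slowly. The errors from bounded cancellation are then as large as the quantities being measured. To remove them, we extend the \emph{compact heart} of Coulbois--Hilion--Lustig~\cite{CHL09} from trees with dense orbits to all very small trees.

\subsection*{Proof outline}

We represent $\phi$ by a completely split train track map. If the backward orbit of $T$ approaches zero, then so do the cancellation constants. Lengths in $T$ are therefore additive over complete splittings, and Perron--Frobenius theory gives the recognition statement (Section~\ref{sec-recognition}).

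For a general $T$, we find a compact subtree $K$ of its completion through which distances factor exactly along reduced words (Section~\ref{sec-heart}). We use $K$ to show that bounded sequences of lengths converge (Section~\ref{sec-bounded}). We then rule out unbounded sublinear growth by applying the recognition statement to a point stabilizer of an auxiliary limit tree (Section~\ref{sec-sublinear}). The remaining cases are linear recurrences with bounded errors (Section~\ref{sec-growth}).

The existence theorem of~\cite{Mut24} is used as a black box. Its uniqueness statements are not used.

\section{Preliminaries}

\subsection{Very small trees}

An isometric action of $F$ on an $\mathbb R$-tree is \underline{very small} if tripod stabilizers are trivial and nontrivial arc stabilizers are maximal cyclic. A \underline{very small tree} is always minimal and not a point. We write $\overline T$ for the metric completion of $T$. If a finitely generated noncyclic subgroup does not fix a point, then its minimal subtree is very small. We use the following results, for $F$ and for such subgroups.

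\begin{itemize}
\item[(T1)] A very small tree is determined among minimal trees by its length function. These length functions, together with $0$, form a closed subset of $\mathbb R^F$. Their projective classes form compactified outer space~\cite{CM87,CL95,Hor17}.
\item[(T2)] Fix a basis of $F$ and a point $x\in T$, and let $L=\sum_s d(x,sx)$, summed over the basis. If $g\in[a,b]$ in the Cayley tree, then $gx$ is within $L$ of $[ax,bx]$~\cite[Lemma~3.1]{BFH97}, \cite[Section~2]{LL03}.
\item[(T3)] $T$ is a graph of actions with finitely many orbits of edges. The edges are arcs of positive length. Each vertex tree is closed, possibly a point, and its stabilizer is finitely generated and acts with dense orbits~\cite{Lev94}.
\item[(T4)] If $T$ has dense orbits, then the point and basis in (T2) can be chosen so that $L$ is arbitrarily small~\cite[Corollary~2.3 and Lemma~4.2]{LL03}.
\item[(T5)] Point stabilizers are finitely generated. There are finitely many orbits of directions based at branch points with trivial stabilizer~\cite[Theorem~III.2]{GL95}.
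\end{itemize}

We also need two elementary facts about isometries of trees. First,
\begin{equation}\label{eq-length}
\|g\|=\max\{0,\ d(x,g^2x)-d(x,gx)\}\quad\text{for every point }x.
\end{equation}
Second, if $s_1,\dots,s_l$ satisfy $\|s_i\|,\|s_is_j\|\le\epsilon$, then some point is moved at most $2\epsilon$ by every~$s_i$. Indeed, their axes or fixed sets are pairwise within $\epsilon/2$, and Helly's theorem applies to the $\epsilon/4$-neighbourhoods. We call this the \underline{displacement bound}.

The next lemma is the standard commutator argument.

\begin{lem}\label{lem-commute}
Let $T$ be very small and $y,z\in\overline T$, with $d(y,z)>12\epsilon$. Any two elements that move both $y$ and $z$ by at most $\epsilon$ commute.
\end{lem}

\begin{proof}
Let $s,t$ be such elements. Away from the $\epsilon$-neighbourhoods of $y$ and $z$, each of $s^{\pm1},t^{\pm1}$ acts on $[y,z]$ as a translation by at most $\epsilon$. So the commutator $b=[s,t]$ and its conjugates $sbs^{-1},tbt^{-1}$ fix a common arc, and they commute. If $b\ne1$, then $s$ and $t$ both lie in the maximal cyclic subgroup containing $b$, which is absurd.
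\end{proof}

\subsection{Train tracks}

There is $q=q(N)$ such that $\psi^q$ is (forward) rotationless for every $\psi\in\Out(F)$~\cite[Lemma~4.42]{FH11}. This is the $q$ of the Main Theorem. Fix a rotationless $\phi$. It is represented by a relative train track map $f\colon G\to G$ that is a \emph{CT}~\cite[Theorem~4.28]{FH11}, with strata $H_r$ and filtration $G_r=H_1\cup\dots\cup H_r$.

Paths are reduced and have endpoints at vertices. For a path or circuit $\gamma$, write $\gamma_n=f^n_\#(\gamma)$ for its tightened $n$-th image. Its \underline{height} is the least $r$ with $\gamma\subset G_r$. It is a \underline{Nielsen path} if it is a path with $\gamma_1=\gamma$. A decomposition $\gamma=\sigma^1\cdots\sigma^l$ is a \underline{splitting} if $\sigma^1_n\cdots\sigma^l_n$ is reduced for all~$n$. We use these properties of CTs; see~\cite[Section~4]{FH11} and~\cite[Part~I, Section~1.5]{HM20}.

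\begin{itemize}
\item[(C1)] There are three kinds of strata. A \underline{zero} stratum is a tree that maps into lower strata. An \underline{EG} stratum has a primitive transition matrix $M_r$ with Perron--Frobenius eigenvalue $\lambda_r>1$. An \underline{NEG} stratum is a single edge $E$, which is either fixed or has a splitting $f(E)=E\cdot u$ with $u$ a nontrivial closed path of lower height. If $u$ is a Nielsen path, then $E$ is \underline{linear} and $u=w^t$, where $t\neq0$ and the \underline{twist path} $w$ is a closed Nielsen path forming a root-free circuit. If $u$ is not a Nielsen path, we call $E$ \underline{superlinear}.
\item[(C2)] A \underline{term} is an edge of an EG or NEG stratum, an indivisible Nielsen path, an exceptional path, or one of finitely many taken connecting paths in zero strata. An exceptional path has the form $Ew^k\bar E'$, where $f(E)=Ew^t$ and $f(E')=E'w^{t'}$ are linear edges with $t\ne t'$ and $tt'>0$. A splitting into terms, with each connecting path maximal in its stratum, is \underline{complete}. Complete splittings are unique. If $\gamma$ is a term or is completely split, then $\gamma_1$ has a complete splitting that refines the induced one.
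\item[(C3)] For every path or circuit $\gamma$, the iterate $\gamma_n$ is completely split for large $n$ (unless trivial).
\item[(C4)] If $H_r$ is EG and $E\subset H_r$, then $E_n$ is called an \underline{$r$-tile}. It is $r$-legal and begins and ends with edges of $H_r$. Its terms of height $r$ are exactly its $H_r$-edges. If $E$ is an NEG edge, then $E$ is the first term of $f(E)$.
\item[(C5)] Certain fixed vertices are \underline{principal}, including the endpoints of all NEG edges and indivisible Nielsen paths. Periodic directions at principal vertices are fixed. Any other periodic vertex has exactly two periodic directions, and they lie in the same EG stratum.
\end{itemize}

Fix a maximal tree in $G$, and use the remaining edges as a basis of $F$. Each path then spells a reduced word, and we use the same symbol for the path and the word. Reduced concatenations spell reduced products, and circuits spell cyclically reduced words.

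A \underline{piece} is a sequence of paths, indexed by large $n$, of one of the following forms or its reverse. Here $k,t$ are fixed integers and $t\ne0$.
\begin{itemize}
\item[(P1)] A constant path with principal endpoints.
\item[(P2)] $w^{tn+k}$, where $w$ is a twist path.
\item[(P3)] $E_{n-k}$, where $E$ is a superlinear edge.
\item[(P4)] $E_{n-k}$, where $E$ is an EG edge.
\end{itemize}
Only pieces of type (P4) can have endpoints that are not principal. A sequence of paths or circuits is \underline{regular} if, for large $n$, it is the reduced concatenation of a fixed finite list of pieces.

\begin{lem}\label{lem-pieces}
For every path or circuit $\gamma$, the sequence $(\gamma_n)$ is regular. The pieces can be chosen to have height at most that of $\gamma$, and so that each piece of type \textup{(P2)} is adjacent to an edge that does not occur in its twist path.
\end{lem}

\begin{proof}
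By (C3), it suffices to treat terms. For a connecting path, apply $f_\#$ and induct on height. The iterates of linear edges and exceptional paths are $Ew^{tn}$ and $Ew^{k+(t-t')n}\bar E'$, and $E$ does not occur in $w$. The iterates of any other term form a single piece.
\end{proof}

\begin{lem}\label{lem-rays}
Let $E$ be a superlinear edge and $p=1$, or let $E$ be an EG edge whose initial direction has period $p$. Then the paths $E_{pn}$ increase to a ray $X_E$ that is not eventually periodic.
\end{lem}

\begin{proof}
There is a splitting $E_p=E\cdot u$, and the length of $u_{pn}$ tends to infinity. In the EG case, this is because $u$ contains an edge in the stratum of $E$. In the superlinear case, $(u_n)$ is regular and not eventually constant, as $f_*$ is injective and $u_1\ne u$.

Lift $f^p$ to the universal cover so that it fixes the initial vertex of a lift of $X_E$. If this ray ended at $g^\infty$ with $g$ root-free, then the corresponding automorphism would fix $g$. The lifted map would commute with $g$, so it would move points of the axis of $g$ a bounded distance. But it moves the end of $E_{pn}$ by the length of $u_{pn}$.
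\end{proof}

By (C4), a piece of type (P4) converges to a ray $X_E$ along each residue class modulo a suitable integer. If its initial vertex is eventually principal, then the whole sequence converges to one such ray, by (C5).

\subsection{Laminations and dominating trees}

The attracting laminations $\Lambda_r$ of $\phi$ are in bijection with the EG strata $H_r$, and $\lambda(\Lambda_r)=\lambda_r$. The leaves of $\Lambda_r$ are the lines whose finite subpaths all lie in $r$-tiles, and some leaf contains every $r$-tile~\cite[Sections~3.1 and~3.3]{BFH00}. An element $g$ is \underline{attracted} to $\Lambda_r$ if every leaf segment of $\Lambda_r$ occurs in the axis of $\phi^n(g)$ for infinitely many $n\ge0$.

\begin{thm}[{\cite[Main Theorem]{Mut24}}]\label{thm-mut}
For each dominating lamination $\Lambda$ of $\phi$, there is a very small tree $\delta_\Lambda$ such that $\delta_\Lambda\phi=\mu\,\delta_\Lambda$ for some $\mu>1$, and the loxodromic elements of $\delta_\Lambda$ are exactly those attracted to $\Lambda$. Every nonzero nonnegative combination of the $\delta_\Lambda$ is a very small tree.
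\end{thm}

Here the $\delta_\Lambda$ are the factors of the complete dominating tree. Positive combinations come from rescaling the factors, and the others are limits of these. If $\phi=\psi^q$, then $\cD[\psi]$ is the set of all these combinations.

\section{Recognizing dominating trees}\label{sec-recognition}

Fix $\psi\in\Out(F)$ and a CT $f\colon G\to G$ for $\phi=\psi^q$.

\subsection{Letters}

A \underline{letter} is an unoriented term that is an EG edge, a superlinear edge, or a connecting path. There are finitely many letters. If a term $\sigma$ is not a letter, then no term of $\sigma_1$ is a letter. For a linear edge, this holds because the terms of a completely split Nielsen path are Nielsen paths, by the uniqueness in (C2). The other cases are immediate.

A term or a completely split path or circuit $\gamma$ \underline{reaches} a letter $\tau$ if $\tau$ is a term of some $\gamma_n$ with $n\ge0$. By primitivity, it makes sense to reach an EG stratum, or for an EG stratum to reach a letter.

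\begin{lem}\label{lem-attract}
A completely split circuit is attracted to $\Lambda_r$ if and only if it reaches $H_r$. Similarly, $\Lambda_r\subset\Lambda_s$ if and only if $H_s$ reaches $H_r$. For each EG stratum $H_s$, there is a completely split circuit $\gamma^s$ that reaches the same letters as $H_s$.
\end{lem}

\begin{proof}
The ``if'' statements are clear. For the converses, we show that a completely split path or periodic line containing a sufficiently long $r$-tile has a term that is an edge of $H_r$.

Let $\alpha$ be the union of the terms that share an edge with the tile. Weight the edges of $H_r$ by the Perron--Frobenius eigenvector, so that $f_\#$ multiplies the weight of an $r$-legal path by $\lambda_r$. By bounded cancellation, each application of $f_\#$ cancels a bounded amount of weight from the ends of such a subpath. So if the tile is long, then the number of $H_r$-edges in $\alpha_n$ grows exponentially. Suppose no term of $\alpha$ is an edge of $H_r$. Then each term has height less than $r$, or is a Nielsen or exceptional path. That number then grows at most linearly, a contradiction.

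For the last statement, choose an $s$-tile that crosses some oriented edge of $H_s$ twice. The subpath from the start of one occurrence to the start of the other closes up to the required circuit.
\end{proof}

Let $\cA$ be the set of letters that are terms of completely split circuits. It contains all EG edges and is closed under reaching. For $\sigma,\tau\in\cA$, let $M(\sigma,\tau)$ be the number of terms of $\sigma_1$ equal to $\tau$. For $a\in\mathbb R^{\cA}$ and a completely split circuit $\gamma$, let $\langle a,\gamma\rangle$ be the sum of $a(\sigma)$ over the terms $\sigma$ of $\gamma$ that are letters. Then
\[ \langle a,\gamma_1\rangle=\langle Ma,\gamma\rangle. \]

The matrix $M$ is block triangular with respect to height. By (C4), its diagonal block $M_r$ is primitive for an EG stratum, is $(1)$ for a superlinear edge, and is zero for a zero stratum. For a nonzero block, let $\lambda_r$ be its Perron--Frobenius eigenvalue and $\nu_r$ a positive right eigenvector, extended by zero to~$\cA$. The sequence $\lambda_r^{-l}M^l\nu_r$ is nondecreasing in $l$. We call $r$ \underline{distinguished} if this sequence is bounded. Its limit $v_r$ then satisfies $Mv_r=\lambda_rv_r$, and $v_r$ is positive exactly on the letters that reach $H_r$.

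The following is a case of a classical fact about nonnegative matrices; compare~\cite{Pul71}.

\begin{lem}\label{lem-core}
Let $(a_k)_{k\ge0}$ be nonnegative vectors with $a_k=Ma_{k+1}$. Then there are $\kappa_r\ge0$ such that $a_k=\sum_r\kappa_r\lambda_r^{-k}v_r$ for all $k$, where $r$ ranges over the distinguished indices.
\end{lem}

\begin{proof}
Induct on the number of blocks on which the sequence is not identically zero. Let $r$ be the lowest one. On this block $a_k=M_ra_{k+1}$, so $M_r\neq0$. High powers of $M_r$ map the nonnegative cone into arbitrarily small projective neighbourhoods of $\nu_r$. Hence $a_k$ restricts to $\kappa\lambda_r^{-k}\nu_r$ on the block, for some $\kappa>0$. It follows that
\[ a_k=M^la_{k+l}\ge\kappa\lambda_r^{-k}\cdot\lambda_r^{-l}M^l\nu_r\quad\text{for all }l. \]
So $r$ is distinguished and $a_k\ge\kappa\lambda_r^{-k}v_r$. Subtract the right-hand side and apply the induction hypothesis.
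\end{proof}

\subsection{Backward orbits that approach zero}

\begin{thm}\label{thm-recognition}
For $\psi\in\Out(F)$ and a very small tree $T$, the following are equivalent:
\begin{enumerate}
\item $0$ is an accumulation point of $(T\psi^{-n})_{n\ge0}$;
\item there is $\theta<1$ such that $\|\psi^{-n}(g)\|_T=O(\theta^n)$ for each $g\in F$;
\item $T\in\cD[\psi]$.
\end{enumerate}
Moreover, $\delta_\Lambda\phi=\lambda(\Lambda)\delta_\Lambda$ for each dominating $\Lambda$.
\end{thm}

\begin{proof}
Theorem~\ref{thm-mut} gives $(3)\Rightarrow(2)$, and $(2)\Rightarrow(1)$ is trivial. Assume (1), and set $T_n=T\phi^{-n}$. Pass to a residue class modulo $q$ and use continuity of the action. This gives $T_n\to0$ along a subsequence, to which we restrict $n$.

\smallskip\noindent\emph{Step 1: lengths are additive.}
By the displacement bound, there are $x_n\in T_n$ for which the constants $L_n$ of (T2) tend to $0$. Put $|g|_n=d(x_n,gx_n)$ in $T_n$. By (T2), $|gh|_n=|g|_n+|h|_n+O(L_n)$ for reduced products. By~\eqref{eq-length}, $\|g\|_{T_n}=|g|_n+O(L_n)$ for cyclically reduced $g$. So for fixed $k\ge0$ and a completely split circuit $\gamma$,
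\begin{equation}\label{eq-additive}
\|\gamma\|_{T_k}=\|\gamma_{n-k}\|_{T_n}=\sum_{\sigma\text{ a term of }\gamma}|\sigma_{n-k}|_n+O(L_n).
\end{equation}

A twist path $w$ represents a $\phi$-fixed conjugacy class, so $\|w\|_{T_n}$ is constant in $n$, and hence zero. Therefore $|w^j|_n\le|w|_n=O(L_n)$, uniformly in $j$. It follows that $|\sigma_{n-k}|_n\to0$ for every term $\sigma$ that is not a letter.

For $\sigma\in\cA$, equation~\eqref{eq-additive} shows that $|\sigma_{n-k}|_n$ is bounded. After a diagonal extraction, it converges to a number $a_k(\sigma)$, for all $\sigma$ and $k$. Then $\|\gamma\|_{T_k}=\langle a_k,\gamma\rangle$. Decomposing $\sigma_{n-k}=(\sigma_1)_{n-k-1}$ along the terms of $\sigma_1$ gives $a_k=Ma_{k+1}$.

\smallskip\noindent\emph{Step 2: decomposition into eigenfunctions.}
Write $a_k=\sum\kappa_r\lambda_r^{-k}v_r$ using Lemma~\ref{lem-core}. If $\lambda_r=1$, choose $\gamma$ with $\langle v_r,\gamma\rangle>0$. Then $\|\gamma\|_{T_k}\ge\kappa_r\langle v_r,\gamma\rangle$ for all $k$, which forces $\kappa_r=0$. So only EG strata occur.

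For a distinguished EG stratum $H_r$ and an element $g$ represented by a circuit $\gamma$, define
\[ \eta_r(g)=\lambda_r^{-k}\langle v_r,\gamma_k\rangle\quad\text{for large }k. \]
This does not depend on $k$, and $\eta_r\circ\phi=\lambda_r\eta_r$. By Lemma~\ref{lem-attract}, $\eta_r(g)>0$ exactly when $g$ is attracted to~$\Lambda_r$. Since $\|g\|_T=\|\gamma_k\|_{T_k}=\langle a_k,\gamma_k\rangle$ for large $k$, we get
\begin{equation}\label{eq-decomp}
T=\sum_r\kappa_r\eta_r.
\end{equation}

\smallskip\noindent\emph{Step 3: identifying the eigenfunctions.}
Let $H_r$ be a distinguished EG stratum and $\Lambda_s\supsetneq\Lambda_r$. On the block of $H_s$, the vector $v_r$ is positive and satisfies $\lambda_rv_r=M_sv_r+b$, with $b\ge0$ and $b\ne0$. Pairing with the left Perron--Frobenius eigenvector of $M_s$ gives $\lambda_r>\lambda_s$. So $\Lambda_r$ is dominating.

Now let $\Lambda_r$ be any dominating lamination. Apply Steps 1 and 2 to $\delta_{\Lambda_r}$, and write $\delta_{\Lambda_r}=\sum\kappa'_s\eta_s$. As $\delta_{\Lambda_r}$ is an eigenfunction of $\phi$, the $\lambda_s$ with $\kappa'_s>0$ are all equal. If $\kappa'_s>0$, then $\gamma^s$ is loxodromic in $\delta_{\Lambda_r}$, so $\Lambda_r\subset\Lambda_s$. Since $\gamma^r$ is loxodromic, some $s$ with $\kappa'_s>0$ also has $\Lambda_s\subset\Lambda_r$. Thus $\kappa'_r>0$. No other $s$ occurs, because $\Lambda_r$ is dominating. Hence $\delta_{\Lambda_r}=\kappa'_r\eta_r$. This proves the last assertion, and together with~\eqref{eq-decomp} it proves (3).
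\end{proof}

\section{Hearts of very small trees}\label{sec-heart}

No automorphism appears in this section. Fix a very small tree $T$, a basis of $F$ with Cayley tree~$\cC$, and a point $x$ in a vertex tree of (T3).

\subsection{Compactness}

Write $a\perp b$ if $1\in[a,b]$ in $\cC$, that is, if the reduced words $a,b$ do not have a common first letter. The \underline{heart} $K$ is the closure in $\overline T$ of
\[ K_0=\bigcup_{a\perp b}\,[x,ax]\cap[x,bx]. \]
It is a subtree containing $x$. For trees with dense orbits, it is a variant of the compact heart of~\cite{CHL09}.

\begin{prop}\label{prop-heart}
The heart $K$ is compact. If $gh$ is a reduced product, then every segment from $K$ to $ghK$ meets $gK$.
\end{prop}

\begin{proof}
For the second statement, we may assume $g,h\neq1$. Put $a=g^{-1}$ and $b=h$, so $a\perp b$. If a segment from $aK$ to $bK$ misses $K$, then $aK$ and $bK$ meet the same component $U$ of $\overline T\setminus K$. The set $U$ is open and its complement is convex.

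Choose $y\in K_0$ with $ay\in U$. By definition of $K_0$, we have $y\in[x,a_1x]$ for some $a_1$ such that $aa_1$ is reduced. One endpoint of $[ax,aa_1x]$ lies in $U$. Thus $a'x\in U$ for some word $a'$ with prefix~$a$. Likewise, $b'x\in U$ for some word $b'$ with prefix $b$. Then $a'\perp b'$ and $[x,a'x]\cap[x,b'x]$ meets $U$, contradicting $K_0\subset K$.

\smallskip
We now show that $K_0$ is totally bounded. Let $Y$ range over the closed edges and nondegenerate vertex trees of (T3). Let $\mathcal E_Y$ be the set of edges $\{g,gs\}$ of $\cC$ for which $[gx,gsx]\cap Y$ is nondegenerate, and let $\cC_Y$ be its convex hull. Each segment $[x,sx]$ overlaps finitely many $Y$. So the pairs $(Y,e)$ with $e\in\mathcal E_Y$ form finitely many $F$-orbits. As $\Stab(Y)$ is finitely generated, it acts cocompactly on $\cC_Y$. Hence the pairs $(Y,g)$ with $g\in\cC_Y$ also form finitely many $F$-orbits, and $1\in\cC_Y$ for only finitely many $Y$.

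If $a\perp b$ and $[x,ax]\cap[x,bx]\cap Y$ is nondegenerate, then both $[1,a]$ and $[1,b]$ contain an edge of~$\mathcal E_Y$. So $1\in\cC_Y$. It therefore suffices to show that $K_0\cap Y$ is totally bounded when $Y$ is a vertex tree with $1\in\cC_Y$.

Let $\rho(g)$ be the projection of $gx$ to $Y$. It does not change when $g$ is replaced by its projection to $\cC_Y$. So $K_0\cap Y$ is covered by the segments $[\rho(1),\rho(a)]\cap[\rho(1),\rho(b)]$, with $a\perp b$ in $\cC_Y$. Given $\epsilon>0$, apply (T4) to the minimal subtree of $\Stab(Y)$. We obtain a point $y\in Y$ and a basis of $\Stab(Y)$ whose constant in (T2) is less than $\epsilon$. Since the orbit of $y$ is dense in $Y$, there is a $\Stab(Y)$-equivariant map $j$ from the vertices of $\cC_Y$ to $\Stab(Y)$ with $d(j(g)y,\rho(g))<\epsilon$.

The map $j$ is a quasi-isometry between locally finite trees. So there is a finite set $Z\subset\Stab(Y)$ that meets the Cayley geodesic $[j(a),j(b)]$ whenever $a\perp b$. By (T2), the segment $[\rho(a),\rho(b)]$ passes within $2\epsilon$ of $zy$ for some $z\in Z$. It follows that $[\rho(1),\rho(a)]\cap[\rho(1),\rho(b)]$ lies within $2\epsilon$ of $[\rho(1),zy]$. Thus $K_0\cap Y$ lies within $2\epsilon$ of a finite tree.
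\end{proof}

\subsection{Kernels and gaps}

Let $\Delta=\diam K$, and let $\pi\colon\overline T\to K$ be the closest point projection. For $g\in F$ and $y,z\in K$, define
\[ D_g(y,z)=d(y,gz),\qquad P_g(z)=\pi(gz),\qquad A(g)=P_g(K),\qquad c(g)=d(K,gK). \]
We call $D_g$ the \underline{kernel} and $c(g)$ the \underline{gap} of $g$. The subtree $A(g)$ equals $K\cap gK$ if $c(g)=0$, and it is a point otherwise. In either case $\diam A(g)=\diam A(g^{-1})$, and
\begin{equation}\label{eq-rankone}
0\le D_g(y,z)-\bigl(d(y,A(g))+c(g)+d(z,A(g^{-1}))\bigr)\le\diam A(g).
\end{equation}
The map $P_g$ is $1$-Lipschitz and satisfies $d(y,P_gz)=D_g(y,z)-\min D_g(\cdot,z)$. So uniform convergence of kernels implies uniform convergence of the maps $P_g$.

\begin{lem}\label{lem-product}
If $gh$ is a reduced product, then:
\begin{enumerate}
\item[\textup{(a)}] $D_{gh}(y,z)=\min_{y'\in K}\bigl(D_g(y,y')+D_h(y',z)\bigr)$;
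\item[\textup{(b)}] $P_{gh}=P_g\circ P_h$, and in particular $A(gh)\subset A(g)$;
\item[\textup{(c)}] $c(g)+c(h)\le c(gh)\le c(g)+c(h)+\Delta$;
\item[\textup{(d)}] if $c(gh)=0$, then $A(g^{-1})$ meets $A(h)$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) restates Proposition~\ref{prop-heart}, and (c) follows because $c(g)=\min D_g$. The segment $[\pi(ghz),ghz]$ meets $gK$, so it contains the projection $gP_h(z)$ of $ghz$ to $gK$. This gives (b). A point of $K\cap ghK$ lies in $gK$, which gives (d).
\end{proof}

Passing to a subword therefore cannot increase $c$ or decrease $\diam A$. We also have
\begin{equation}\label{eq-compare}
c(g)\le d(x,gx)\le c(g)+2\Delta,\qquad\text{and}\qquad c(g)\le\|g\|_T\le c(g)+\Delta\ \text{ if $g$ is cyclically reduced.}
\end{equation}
The second statement follows from (c), since $\|g\|_T=\lim c(g^k)/k$.

\begin{lem}\label{lem-thin}
For each $\epsilon>0$, the set $\{g:\diam A(g)\ge\epsilon\}$ is contained in finitely many cosets $\langle b\rangle g_0$ of cyclic subgroups.
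\end{lem}

\begin{proof}
Partition $K$ into finitely many cells of diameter less than $\epsilon/25$. For each $g$ in the set, choose $y,z\in K\cap gK$ with $d(y,z)\ge\epsilon$. Record the cells containing $y,z,g^{-1}y,g^{-1}z$. If $g$ and $g_0$ have the same record, then $gg_0^{-1}$ moves the two points chosen for $g_0$ by at most $2\epsilon/25$. By Lemma~\ref{lem-commute}, these elements $gg_0^{-1}$ pairwise commute. So they lie in a cyclic subgroup.
\end{proof}

Let $X$ be an infinite reduced word that is not eventually periodic. A coset $\langle b\rangle g_0$ contains only finitely many prefixes of $X$. By Lemma~\ref{lem-thin}, the nested compact sets $A(g)$, for $g$ a prefix of $X$, shrink to a point \underline{$\xi(X)$}. Consequently,
\begin{equation}\label{eq-xi}
g_n\to X\quad\Longrightarrow\quad A(g_n)\to\{\xi(X)\}\ \text{in the Hausdorff metric.}
\end{equation}

Powers of an elliptic element have to be treated separately, as in~\cite{CL95,BFH05}.

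\begin{lem}\label{lem-twist}
If $w$ is elliptic in $T$, then $D_{w^k}$ converges uniformly as $k\to\infty$.
\end{lem}

\begin{proof}
Let $y',z'$ be the projections of $y,z\in K$ to $\Fix(w)$. Then
\[ d(y,w^kz)=d(y,y')+d(y',z')+d(z',z), \]
unless $y'=z'$ and $[y',y]$ overlaps $w^k[z',z]$. If this exception occurred for two values $k\ne k'$, then $w^{k-k'}$ would fix an arc outside $\Fix(w)$. That is impossible, since arc stabilizers are trivial or maximal cyclic. So the kernels converge pointwise. They are equi-Lipschitz on the compact set $K\times K$, so they converge uniformly.
\end{proof}

\section{Asymptotics of lengths}

Fix a CT $f\colon G\to G$ for a rotationless $\phi$, a very small tree $T$, and the heart $K$ for the basis given by the maximal tree of $G$. A sequence of paths is \underline{bounded} if its gaps are bounded. A path $\gamma$ is \underline{bounded} if $(\gamma_n)$ is.

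Let $H_r$ be an EG stratum. If some $r$-tile has positive gap, then $c(E_n)\to\infty$ for every $E\subset H_r$. This follows from Lemma~\ref{lem-product}(c), because $E_n$ contains more and more disjoint copies of that tile. In this case $T$ sees $\Lambda_r$. Otherwise, every leaf segment of $\Lambda_r$ has gap zero and $T$ does not see $\Lambda_r$. In particular, \emph{a bounded piece of type \textup{(P4)} has gap zero}.

\subsection{Bounded sequences converge}\label{sec-bounded}

The first lemma deals with vertices that need not be fixed. It is the reason that no further power of $\phi$ is required.

\begin{lem}\label{lem-junction}
Let $v$ be a periodic vertex that is not principal, with periodic directions $E',E''\subset H_r$. If $T$ does not see $\Lambda_r$, then $\xi(X_{E'})=\xi(X_{E''})$.
\end{lem}

\begin{proof}
Some $r$-tile contains consecutive terms $\tau\cdot E'$. Let $p$ be a common multiple of the periods of all periodic directions. The paths $\tau_{pn}$ end at $v$, so their last piece has type (P4). Hence the reverse of $\tau_{pn}$ converges to the ray of a periodic direction at $v$. This direction is not $E'$, because $\tau\cdot E'$ is a splitting. So every finite subpath of the line $\overline{X_{E''}}X_{E'}$ lies in an $r$-tile and has gap zero. Now apply Lemma~\ref{lem-product}(d) to prefixes of the two rays.
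\end{proof}

\begin{prop}\label{prop-bounded}
Let $(\gamma_n)$ be a bounded regular sequence of paths with principal endpoints. Then $D_{\gamma_n}$ converges uniformly. If $(\gamma_n)$ is instead a regular sequence of circuits and $\|\gamma_n\|_T$ is bounded, then $\|\gamma_n\|_T$ converges.
\end{prop}

\begin{proof}
We prove the first statement by induction on the maximal height of a piece. All pieces are bounded. The vertex at a junction of two pieces is eventually periodic. Cut $\gamma_n$ at the junctions where this vertex is principal. By Lemma~\ref{lem-product}(a), it suffices to treat each resulting part. By (C5), a part is either a single piece of type (P1), (P2) or (P3), or a string of pieces of type (P4).

Type (P1) is trivial. For type (P2), the twist path is elliptic by~\eqref{eq-compare}, and Lemma~\ref{lem-twist} applies.

\smallskip\noindent\emph{A string $\beta_n=\beta^1_n\cdots\beta^l_n$ of type \textup{(P4)}.}
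Each piece has gap zero, and $\diam A(\beta^i_n)\to0$ by Lemma~\ref{lem-rays} and~\eqref{eq-xi}. By~\eqref{eq-rankone} and Lemma~\ref{lem-product}(a), uniformly in $y$ and $z$,
\begin{equation}\label{eq-string}
D_{\beta_n}(y,z)=d(y,A(\beta^1_n))+\sum_{i<l}d\bigl(A(\bar\beta^i_n),A(\beta^{i+1}_n)\bigr)+d(z,A(\bar\beta^l_n))+o(1).
\end{equation}
The endpoints of $\beta_n$ are principal, so $A(\beta^1_n)$ and $A(\bar\beta^l_n)$ converge to points. Along each residue class modulo a suitable integer, $\bar\beta^i_n$ and $\beta^{i+1}_n$ converge to the two rays at a vertex that is not principal. By Lemma~\ref{lem-junction}, the sum tends to zero. So $D_{\beta_n}$ converges.

\smallskip\noindent\emph{Type \textup{(P3)}.}
Let $f(E)=E\cdot u$, so that $E_n=Eu_0u_1\cdots u_{n-1}$. The gaps $c(E_n)$ are nondecreasing and bounded, so they converge. Also $A(E_n)\to\{\xi(X_E)\}$. By~\eqref{eq-rankone}, it remains to show that $A(\bar E_n)$ converges to a point.

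The sequence $(\bar u_n)$ is regular and bounded, with principal endpoints and pieces of lower height. By induction, $P_{\bar u_n}$ converges uniformly to a map $Q$. Put $U_n=u_{n-3}u_{n-2}u_{n-1}$. Then $A(\bar E_n)\subset A(\bar U_n)$ and $A(\bar U_n)\to Q^3(K)$. So it suffices to prove that $\diam A(U_n)\to0$.

If $(u_n)$ has a piece of type (P3) or (P4), this follows from~\eqref{eq-xi} applied to that piece or its reverse. Otherwise $(u_n)$ has a piece of type (P2), since it is not eventually constant. Then $(U_n)$ has three such pieces. Suppose $\diam A(U_n)$ does not tend to zero. By Lemma~\ref{lem-thin}, infinitely many of the closed paths $U_n$ lie in one coset $\langle b\rangle g_0$. Apart from initial and terminal subpaths of bounded length, they run along the periodic line of $b$.

For large $n$, this periodic part contains the second of the three pieces, together with the adjacent edge given by Lemma~\ref{lem-pieces}. That piece is a high power of a twist path $w$, so every edge of the periodic line occurs in $w$. The adjacent edge does not occur in $w$, a contradiction. This proves the first statement.

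\smallskip
Now consider circuits. If some junction is principal, cut there. Apply the first statement to $\gamma_n$ and $\gamma_n\gamma_n$, and conclude with~\eqref{eq-length}. If no junction is principal, then $\gamma_n$ is a cyclic string of type (P4). Take $y=z\in A(\beta^1_n)$ in~\eqref{eq-string}. Lemma~\ref{lem-junction}, applied at every junction, gives $\|\gamma_n\|_T\to0$.
\end{proof}

\subsection{There is no sublinear growth}\label{sec-sublinear}

\begin{prop}\label{prop-linear}
Let $E$ be a superlinear edge with $f(E)=E\cdot u$, and suppose that $u$ is bounded. Then either $E$ is bounded or $c(E_n)\sim Cn$ for some $C>0$.
\end{prop}

\begin{proof}
Identify $F$ with $\pi_1(G,v)$, where $v$ is the terminal vertex of $E$, and let $\Phi=f_*$. The product $g_n=u\Phi(u)\cdots\Phi^{n-1}(u)$ is reduced and $E_n=Eg_n$. So it suffices to study $d(x,g_nx)$.

\smallskip\noindent\emph{Step 1: an auxiliary limit tree.}
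Let $\Sigma$ be the finite set consisting of:
\begin{itemize}
\item the terms of $u$;
\item the terms of $\sigma_1$, for each bounded term $\sigma$ that is an edge or a connecting path; and
\item the Nielsen paths $E'w\bar E'$, for each linear edge $E'$ with twist path $w$.
\end{itemize}
All these paths are bounded. The $f_\#$-image of each is homotopic to a concatenation of paths in $\Sigma$ and their reverses; the third item is included to handle exceptional paths. Let $B\le F$ be the subgroup represented by such concatenations that are closed at $v$. Then $B$ is finitely generated, $u\in B$, and $\Phi(B)\subset B$. Hence $\Phi(B)=B$ by~\cite[Lemma~6.0.6]{BFH00}.

For $g\in B$, the sequence $d(x,\Phi^n(g)x)$ is bounded, so it converges by Proposition~\ref{prop-bounded}. The limits define a $B$-invariant $0$-hyperbolic pseudometric on $B$. It spans a $B$-tree $S$ with a base point $o$, such that
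\[ d(o,go)=\lim_n d(x,\Phi^n(g)x),\qquad \|g\|_S=\lim_n\|\Phi^n(g)\|_T. \]
As $\Phi$ preserves the pseudometric, there is an isometry $h$ of $S$ with $h(go)=\Phi(g)o$. Set $J=uh$ and $\Psi(g)=u\Phi(g)u^{-1}$. Then $Jg=\Psi(g)J$ and $J^ko=g_ko$.

\smallskip\noindent\emph{Step 2: the linear rate.}
For fixed $k$, the product $g_{kl}=\prod_{i<l}\Phi^{ki}(g_k)$ is reduced. By Lemma~\ref{lem-product}(c) and~\eqref{eq-compare},
\[ d(x,g_{kl}x)=\sum_{i<l}d(x,\Phi^{ki}(g_k)x)+O(l), \]
with a constant independent of $k$. The summands converge to $d(o,J^ko)$, and the increments of $d(x,g_nx)$ are bounded. So every accumulation point of $d(x,g_nx)/n$ is within $O(1/k)$ of $d(o,J^ko)/k$. Letting $k\to\infty$ gives $d(x,g_nx)/n\to\|J\|_S$.

We may now assume that $J$ fixes a point, and we must show that $d(x,g_nx)$ is bounded. Since $c(g_n)$ is nondecreasing, a subsequence is enough. Note that $\Psi^n(g)=g_n\Phi^n(g)g_n^{-1}$. Therefore:
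\begin{equation}\label{eq-moves}
\text{for each $g\in B$, the element $\Psi^n(g)$ moves $g_nx$ a bounded distance.}
\end{equation}

\smallskip\noindent\emph{Step 3: the case of a periodic element.}
Suppose $\Psi^p(b)=b$ for some $p\ge1$ and $1\ne b\in B$. By Lemma~\ref{lem-rays}, the $g_n$ converge to an end of $\cC$ that is not fixed by $b$. So the geodesics $[g_n,bg_n]$ have a common vertex for large $n$. By (T2), $d(g_nx,bg_nx)\ge2d(x,g_nx)-O(1)$. Then~\eqref{eq-moves} bounds $d(x,g_{pn}x)$, and we are done.

From now on, assume that $\Psi$ has no nontrivial periodic element in $B$. In particular, no nontrivial cyclic subgroup of $B$ is invariant under a positive power of $\Psi$.

\smallskip\noindent\emph{Step 4: an invariant elliptic subgroup.}
We claim that there are $p\ge1$ and a nontrivial finitely generated subgroup $B'\le B$ that fixes a point of $S$ and satisfies $\Psi^p(B')=B'$. If $B$ fixes a point, take $B'=B$. Otherwise, the minimal subtree $S'$ of $S$ is very small, by (T1). It is $J$-invariant, so $J$ fixes a point in it.

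By (T5), there is an even $p$ such that $J^p$ preserves each $B$-orbit of directions at branch points of $S'$ with trivial stabilizer. The isometry $J^p$ is not the identity on $S'$, since $\Psi^p\ne\mathrm{id}$ and the action is faithful. Choose $y\in S'$ not fixed by $J^p$, and let $z$ be the closest point of $\Fix(J^p)\cap S'$. The direction at $z$ containing $y$ is not preserved by $J^p$.

If $z$ were not a branch point, then $J^p$ would swap its two directions. It would be the only fixed point of $J^p$ in $S'$, hence fixed by $J$, and this contradicts the evenness of $p$. So $z$ is a branch point. By the choice of $p$, its stabilizer $B'$ is nontrivial. This subgroup is finitely generated by (T5), and it is $\Psi^p$-invariant. The claim follows.

\smallskip\noindent\emph{Step 5: exponential decay.}
The group $B'$ is not cyclic; let $s_1,\dots,s_l$ be a basis. For $g\in B'$,
\[ \|\Psi^{pn}(g)\|_T=\|\Phi^{pn}(g)\|_T\to\|g\|_S=0. \]
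These lengths are $O(\theta^n)$ for some $\theta<1$. This is trivial if $B'$ fixes a point of $T$. Otherwise it is Theorem~\ref{thm-recognition}, applied to the minimal $B'$-subtree of $T$ and the automorphism $\Psi^{-p}|_{B'}$.

By the displacement bound, there are points $z_n\in T$ moved $O(\theta^n)$ by each $\Psi^{pn}(s_i)$. Each $\Psi^{p(n+1)}(s_i)$ is a word of fixed length in these elements, so it also moves $z_n$ by $O(\theta^n)$. Since $s_1$ and $s_2$ do not commute, Lemma~\ref{lem-commute} gives $d(z_n,z_{n+1})=O(\theta^n)$. Thus $(z_n)$ is bounded. Finally,~\eqref{eq-moves} and Lemma~\ref{lem-commute} show that $d(z_n,g_{pn}x)$ is bounded. So $d(x,g_{pn}x)$ is bounded.
\end{proof}

\subsection{Growth types}\label{sec-growth}

A sequence has \underline{type} $(\lambda,m)$ if it is asymptotic to $Cn^m\lambda^n$ for some $C>0$. Order types lexicographically. For a completely split path or circuit $\gamma$, let $\mathcal L(\gamma)$ be the set of laminations $\Lambda_r$ such that $\gamma$ reaches $H_r$ and $T$ sees $\Lambda_r$.

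\begin{thm}\label{thm-growth}
For each $g\in F$, the sequence $\|\phi^n(g)\|_T$ either converges or has a type $(\lambda,m)>(1,0)$. Only finitely many types occur.

Suppose $g$ is represented by a completely split circuit $\gamma$. The sequence has a type with $\lambda>1$ if and only if $\mathcal L(\gamma)\ne\emptyset$. In that case, $\lambda$ is the largest stretch factor in $\mathcal L(\gamma)$, and $m+1$ is the largest size of a chain of laminations in $\mathcal L(\gamma)$ with stretch factor $\lambda$.
\end{thm}

\begin{proof}
By (C3), we may assume that $g$ is represented by a completely split circuit $\gamma$. Lemma~\ref{lem-product}(c) and~\eqref{eq-compare} give
\begin{equation}\label{eq-sum}
\|\gamma_n\|_T=\sum_{\sigma\text{ a term of }\gamma}c(\sigma_n)+O(1).
\end{equation}
The same formula holds for the gaps of a completely split path. If $\|\gamma_n\|_T$ is bounded, it converges by Proposition~\ref{prop-bounded}. So it suffices to show, for each term $\sigma$, that $c(\sigma_n)$ is bounded or has a type greater than $(1,0)$, and that the description by $\mathcal L(\sigma)$ holds. The description passes to concatenations, because a term that reaches the top of a chain reaches the whole chain (Lemma~\ref{lem-attract}).

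Nielsen terms are bounded. For linear edges and exceptional paths, $c(\sigma_n)$ equals $n|t|\,\|w\|_T+O(1)$ and $n|t-t'|\,\|w\|_T+O(1)$ respectively. There are finitely many other terms, namely the letters, which accounts for the finiteness of the set of types. We treat letters by induction on height. For a connecting path $\sigma$, apply the induction hypothesis to $\sigma_1$.

\smallskip\noindent\emph{Superlinear edges.}
We have $c(E_{n+1})=c(E_n)+c(u_n)+O(1)$. If $u$ is bounded, use Proposition~\ref{prop-linear}. Otherwise $c(u_n)$ has a type $(\lambda,m)>(1,0)$. Summing shows that $c(E_n)$ has type $(\lambda,m)$ if $\lambda>1$, and type $(1,m+1)$ if $\lambda=1$. In all cases $\mathcal L(E)=\mathcal L(u)$.

\smallskip\noindent\emph{EG edges.}
If $T$ does not see $\Lambda_r$, then the edges of $H_r$ are bounded, and $T$ sees no lamination contained in $\Lambda_r$. Suppose $T$ sees $\Lambda_r$, and let $a_n=(c(E_n))_{E\subset H_r}$. By Lemma~\ref{lem-product}(c) and (C4),
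\[ a_{n+1}=M_ra_n+b_n,\qquad\text{so}\qquad a_n=M_r^na_0+\sum_{i<n}M_r^{\,n-1-i}b_i. \]
Here $b_n\ge0$. Up to a bounded error, its $E$-coordinate is the sum of $c(\sigma_n)$ over the terms $\sigma$ of $f(E)$ of lower height. By induction, either $b_n$ is bounded, or $b_n/(n^m\lambda^n)\to b$ for some type $(\lambda,m)$ and some nonzero $b\ge0$. Let $\Pi=\lim\lambda_r^{-n}M_r^n$, which is a positive matrix. There are three cases.
\begin{itemize}
\item If $b_n$ is bounded or $\lambda<\lambda_r$, then $\lambda_r^{-n}a_n\to\Pi\bigl(a_0+\sum_i\lambda_r^{-i-1}b_i\bigr)$. This vector is positive, since $a_n$ is not identically zero. The type is $(\lambda_r,0)$.
\item If $\lambda=\lambda_r$, then $a_n/(n^{m+1}\lambda^n)\to\Pi b/((m+1)\lambda)>0$. The type is $(\lambda,m+1)$.
\item If $\lambda>\lambda_r$, then $a_n/(n^m\lambda^n)\to\sum_i\lambda^{-i-1}M_r^ib>0$. The type is $(\lambda,m)$.
\end{itemize}
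The set $\mathcal L(E)$ consists of $\Lambda_r$ and the laminations contributed by the lower terms, and $\Lambda_r$ contains all of the latter. So each case agrees with the stated description.
\end{proof}

\section{Limit trees}

We can now assemble the limit.

\begin{thm}\label{thm-limit}
The convergence statement of the Main Theorem holds.
\end{thm}

\begin{proof}
Both $\phi=\psi^q$ and $\phi^{-1}$ are rotationless. Apply Theorem~\ref{thm-growth} to $\phi$ and $T$.

Suppose first that every sequence $\|\phi^n(g)\|_T$ converges. If some limit is nonzero, then $T\phi^n$ converges to a very small tree by (T1), and this tree is fixed by $\phi$. This is case~(2), with $m=0$. If every limit is zero, then $T\in\cD[\psi^{-1}]$ by Theorem~\ref{thm-recognition}. So $T=\sum\kappa_\Lambda\delta_\Lambda$, summed over dominating laminations of $\phi^{-1}$, and
\[ T\phi^n=\sum\kappa_\Lambda\lambda(\Lambda)^{-n}\delta_\Lambda. \]
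The summands of slowest decay give case~(3). Conversely, every $T\in\cD[\psi^{-1}]$ has $T\phi^n\to0$.

Now suppose that some sequence is unbounded, and let $(\lambda,m)$ be the largest type that occurs. Then $T\phi^n/(n^m\lambda^n)$ converges to a nonzero function $T_\infty$. It is a very small tree by (T1), and $T_\infty\phi=\lambda T_\infty$. By Theorem~\ref{thm-growth} and the circuits $\gamma^s$ of Lemma~\ref{lem-attract}, we have $\lambda>1$ exactly when $T$ sees an attracting lamination, and then $\lambda$ and $m$ are as stated in case~(1).

\smallskip
Assume $\lambda>1$. Then $T_\infty\phi^{-n}\to0$, so Theorem~\ref{thm-recognition} gives $T_\infty=\sum\kappa_s\delta_{\Lambda_s}$. The sum is over dominating laminations with stretch factor $\lambda$. No two of these are nested, so $\kappa_s>0$ if and only if $\gamma^s$ is loxodromic in $T_\infty$. By Theorem~\ref{thm-growth}, this happens exactly when $\Lambda_s$ contains one of the longest chains of case~(1). Then $\Lambda_s$ is itself seen by $T$, so it is the top of that chain.

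Conversely, the top $\Lambda$ of a longest chain is dominating. Indeed, any $\Lambda'\supsetneq\Lambda$ is seen by $T$, so $\lambda(\Lambda')\le\lambda$, and equality would lengthen the chain. This completes case~(1).

\smallskip
Finally, assume $\lambda=1$, so that $m\ge1$. Since $T_\infty\phi=T_\infty$, every translation length in $T_\infty$ is that of a completely split circuit. By~\eqref{eq-sum}, it is a sum of limits $\lim c(\sigma_n)/n^m$ over terms $\sigma$. These limits take finitely many values. So the positive translation lengths in $T_\infty$ are bounded away from zero.

Suppose $T_\infty$ had a nondegenerate vertex tree in (T3). By (T4), its stabilizer would have a basis whose elements and pairwise products are all elliptic. The stabilizer would then fix a point, by the displacement bound. This contradicts density of its orbits. So $T_\infty$ is simplicial.
\end{proof}

\begin{proof}[Proof of the Main Corollary]
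The sequence $[T]\psi^{qn}$ converges to $[T_\infty]$. So all accumulation points of the forward $\psi$-orbit of $[T]$ are fixed by $\psi^q$, and in particular so is every recurrent point. By Poincar\'e recurrence, every invariant probability measure is supported on the fixed set of $\psi^q$, and hence has zero entropy. The variational principle finishes the proof.
\end{proof}

\end{document}
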